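# Integral Khovanov homology is not invariant under Conway mutation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct mutant knots whose integral Khovanov homologies, both reduced and unreduced, are not isomorphic as bigraded groups. This disproves the conjecture that the Khovanov homology of knots is invariant under Conway mutation. The examples come from four-strand pretzel knots in which two bands are tied into connected sums of trefoils.

## 1. Introduction

The Jones polynomial is invariant under Conway mutation, and the same has long been conjectured for the Khovanov homology of knots [BN2, ChK]. The best previously known results are the following.

- Wehrli [W1] found mutant *links* with different Khovanov homology. His mutation does not preserve components.
- Wehrli [W2] and Bloom [Bl] proved invariance over $\mathbb F_2$. Bloom also proved it for odd Khovanov homology over $\mathbb Z$.
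- Kotelskiy, Watson and Zibrowius proved invariance of the Rasmussen invariants $s^{\mathbf k}$ [KWZ1] and of reduced Khovanov homology of knots [KWZ2] over every field $\mathbf k$. They leave the integral case open.
- Sano [Sa] found an additional operator that distinguishes the Conway and Kinoshita–Terasaka knots, although their Khovanov homology groups agree.

We show that the conjecture is false.

**Theorem 1.1.** *Let $p\in\{2,3\}$ and $r\ge1$. There are knots $K,K'$, related by a single Conway mutation, such that for some $k>r$ the reduced Khovanov homologies $\widetilde{Kh}(K;\mathbb Z)$ and $\widetilde{Kh}(K';\mathbb Z)$ have different numbers of summands $\mathbb Z/p^k$ in some bidegree. The same conclusion holds for the unreduced homologies of $K$ and $K'$.*

Consequently, none of the following is a mutation invariant of knots: Bar-Natan's universal complex, Khovanov homology over $\mathbb Z/2^k$ for large $k$, and the Lipshitz–Sarkar stable homotopy type [LS]. In particular, the main theorem of [KWZ2] does not extend from fields to $\mathbb Z$.

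### The knots

Fix a prime $p$ and a knot $K_0$ such that

> **(H)** some twisted Whitehead double $D$ of $K_0$ has $s^{\mathbb Q}(D)\ne s^{\mathbb F_p}(D)$.

Lewark and Zibrowius showed that (H) holds for $p=2$ and the trefoil, using the 3-twisted positive double [LZ2, §2]. They also showed it for $p=3$ and $T(3,4)$ [LZ1]. These published calculations are the only computer input we use. Schütz conjectures that every prime occurs [Sc, Conjecture 6.2], and our proof applies to every prime that does.

Let $J$ be the tangle formed by two parallel copies of the long knot $K_0$, running from top to bottom. Let $\sigma$ be a vertical half twist, and let products denote vertical stacking. Writing $\Pr$ for the pretzel closure of a row of tangles, put

$$K_{n,m}=\Pr(\sigma^{2m}J^n,\ \sigma^{2m+1}J^n,\ \sigma^3,\ \sigma^{-3}),\qquad K'_{n,m}=\Pr(\sigma^{2m}J^n,\ \sigma^3,\ \sigma^{2m+1}J^n,\ \sigma^{-3}).$$

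These are knots, because exactly one column has an even number of half twists. Each column bounds a band, so it is isotopic to its rotation about the vertical axis. Rotating the two middle columns together is therefore a mutation from $K_{n,m}$ to $K'_{n,m}$.

For a finitely generated abelian group $M$, let $t_L(M)$ be the number of summands $\mathbb Z/p^k$ with $k>L$.

**Theorem 1.2.** *Assume (H). After possibly replacing $J$ by its reflection in a horizontal plane, there are numbers $L_n\to\infty$ with the following property. If $n$ is large, and $m$ is large depending on $n$, then $t_{L_n}$ takes different values on $\widetilde{Kh}(K_{n,m};\mathbb Z)$ and $\widetilde{Kh}(K'_{n,m};\mathbb Z)$ in some bidegree.*

We do not give explicit values of $n$ and $m$. We also do not decide whether unreduced Khovanov homology over $\mathbb Q$ is mutation invariant.

### Outline

An infinite twist region carries a periodicity operator $u$, so a diagram with two such regions gives a module over $\mathbb Q[u_1,u_2]$. In §6 we show by hand that mutation can change the rank of the map from this module to its localization at $u_1u_2$.

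Hypothesis (H) turns that rank into torsion. In §§3–4 we encode $J$ by a complex over $\mathbb Z[u]$ whose $u$-tower starts in different degrees over $\mathbb Q$ and $\mathbb F_p$. In §5 we show that high tensor powers of such a complex record the rank as a number of very large cyclic summands.

## 2. Conventions and quoted results

Let $\mathsf{Cob}$ be Bar-Natan's category $\mathrm{Cob}_{/l}$ over $\mathbb Z$ for diagrams with four ends NW, NE, SE, SW, with sums and shifts adjoined [BN1]. We use its description in [KWZ1] and [KWZ2, §2]. Every object is isomorphic to a sum of shifts of $\mathbb 1$ (two vertical arcs) and $e$ (two horizontal arcs). With $S$ the saddle and $b=S^2$,

$$\operatorname{End}(\mathbb 1)=\mathbb Z[b,c]/(bc),\qquad \operatorname{End}(e)=\mathbb Z[a,b]/(ab).$$

The morphisms between $\mathbb 1$ and $e$, in either direction, are $\mathbb Z[b]S$.

Let $x_y$ denote a dot at the point $y$. Differences of dots are defined over $\mathbb Z$, and

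$$a=x_{SW}-x_{NW}=x_{SE}-x_{NE},\qquad c=x_{NE}-x_{NW}=x_{SE}-x_{SW}.$$

These are $D_\bullet$ and $D_\circ$ in [KWZ2]. The elements $a,b,c$ are central, $a$ vanishes on $\mathbb 1$, and $c$ vanishes on $e$. The element $G=b-a-c$ adds a handle at NW. Over $\mathbb Q$ we normalize a single dot to be half a handle.

Bidegrees are written $(h,q)$. The saddle has $q$-degree $-1$, differentials have bidegree $(1,0)$, and Koszul signs are governed by $h$. We use the same letter for a tangle and its complex.

We write $XY$ for $X$ stacked above $Y$, and $X+Y$ for $X$ placed to the left of $Y$. The units are $\mathbb 1$ and $e$, respectively. Bounded complexes have duals for both products, given by reflection. We normalize

$$\sigma=[h^{-1}q^{-1}e\xrightarrow{S}\mathbb 1],\qquad\text{so that}\qquad \sigma e\simeq h^{-1}q^{-2}e.$$

We use three known facts.

**(F1) The universal complex** [N, KWZ1]. A based knot $K$ has a finite free complex $BN(K)$ over $\mathbb Z[G]$. Up to fixed shifts:

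- The cone of $G$ computes $\widetilde{Kh}(K)$, and base change to $\mathbb Z[x]/(x^2)$ by $G\mapsto2x$ computes $Kh(K)$.
- Over a field $\mathbf k$, the $q$-degree of the generator of the free part of the homology is $s^{\mathbf k}(K)$.
- Connected sum corresponds to tensor product.
- If $K$ is the union of $X$ and the mirror of $Y$, then $BN(K)\simeq\operatorname{Hom}(Y,X)$.

**(F2) Dot sliding** [BN2; KWZ2, §6]. On $BN(K)$, the difference $x_y-x_{y'}$ is homotopic to $0$ or $\pm G$, according as an arc of $K$ from $y$ to $y'$ passes through crossings an even or odd number of times. The homotopies commute with dots. If a tangle joins NW to NE, then $c\simeq0$ on its complex. Over $\mathbb Q$, sliding a dot through a crossing changes its sign, up to homotopy.

**(F3) Geography** [KWZ2]. Put

$$U_j=[\mathbb 1\xrightarrow{S}e\xrightarrow{a}e\xrightarrow{b}\cdots\xrightarrow{a}e\xrightarrow{S}\mathbb 1],$$

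with $2j$ copies of $e$. Over a field $\mathbf k$ there are an integer $m_{\mathbf k}$, a shift $\mathsf s_{\mathbf k}$, and a finite sum $Z$ of shifted $U_j$ such that

$$\operatorname{Cone}(G|J)\simeq\operatorname{Cone}(G|\mathsf s_{\mathbf k}\sigma^{m_{\mathbf k}})\oplus\operatorname{Cone}(c|Z).\tag{1}$$

Indeed, by Theorem B of [KWZ2], in the precise form of their §3, the left side is a sum of rational and special curves. Its pairing with $e$ has dimension one, since that closure of $J$ is the unknot. By [KWZ2, §6], a component of slope zero contributes $0$ if it is special and $2$ if it is rational. Any other component contributes its length times the absolute value of the numerator of its slope. So there is one component $\mathbf r_1$ of slope $1/m$ for some integer $m$, and all others are $\mathbf s_{2j}(0)=\operatorname{Cone}(c|U_j)$.

## 3. The infinite twist

Consider the two-strand projector of Cooper–Krushkal and Rozansky [CK, R]:

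$$P=[\cdots\xrightarrow{a}e_3\xrightarrow{b}e_2\xrightarrow{a}e_1\xrightarrow{S}\mathbb 1],\qquad e_k=h^{-k}q^{1-2k}e.$$

It satisfies $Pe\simeq0\simeq eP$. For $m\ge0$, its subcomplex on $\mathbb 1,e_1,\dots,e_m$ is equivalent to $\sigma^m$.

The periodicity map $u:P\to P$ (compare [H]) is $S:\mathbb 1\to e_2$ together with the identities $e_k\to e_{k+2}$. It has bidegree $(-2,-4)$ and satisfies $cu=0$. Cancelling the identity arrows shows that $\operatorname{Cone}(u^j)\simeq U_j$.

Start with the dg category of bounded-above complexes over $\mathsf{Cob}$. Adjoin to its morphism complexes an exterior variable $\epsilon$ of bidegree $(-1,-2)$ with $d\epsilon=c$, and close under finite twisted complexes. Call the result $\bar{\mathcal C}$, and write $\overline{\operatorname{Hom}}$ for its morphism complexes. Vertical stacking extends to $\bar{\mathcal C}$, because $c$ is the same operator at the top, middle and bottom of a stack.

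Define

$$E=\mathbb Z[u]\otimes\textstyle\bigwedge(\zeta),\qquad \zeta=u\epsilon.$$

It is convenient to use the *degree* $\delta=h-q/2$ and the *weight* $-q/4$. The algebra $E$ lies in degree $0$, and $u$ has weight $1$. Differentials raise degree by one and preserve weight.

**Lemma 3.1.** *The map $E\to\overline{\operatorname{End}}(P)$ is a quasi-isomorphism. The maps $a,b,c$ are null-homotopic on $P$ in $\bar{\mathcal C}$.*

*Proof.* Since $eP\simeq0$, the complex $\operatorname{Hom}(e,P)$ is acyclic. Thus $\operatorname{End}(P)$ is quasi-isomorphic to

$$\operatorname{Hom}(\mathbb 1,P)=[\cdots\xrightarrow{b}\mathbb Z[b]S\xrightarrow{0}\mathbb Z[b]S\xrightarrow{S}\mathbb Z[b,c]/(bc)].$$

Its homology is $\mathbb Z[c,u]/(cu)$, and the classes of $a,b$ are zero. After adjoining $\epsilon$, the homology is $\mathbb Z[u]\oplus u\epsilon\,\mathbb Z[u]=E$. ∎

**Lemma 3.2.** *For each bounded complex $X$ there is a finite complex $W(X)$ of graded free $E$-modules with $PX\simeq P\otimes_EW(X)$ in $\bar{\mathcal C}$. The functor $W$ is monoidal up to homotopy. In particular, it takes stacking to $\otimes_E$ and preserves duals.*

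*Proof.* Since $Pe\simeq0$, the object $PX$ lies in the triangulated subcategory generated by shifts of $P$. By Lemma 3.1, the functor $P\otimes_E-$ identifies this subcategory with the homotopy category of finite free $E$-complexes.

The natural map $PXY\to PXPY$ is an equivalence because $PXe\simeq0$. Hence $X\mapsto PX$ is monoidal, with $P$ as the unit of the target.

It remains to identify the product in the target. Let $\mathcal P$ be the full dg subcategory on the mutually equivalent objects $P,PP,PPP,\dots$. Its morphism complexes have homology only in degree $\delta=0$. Truncation gives quasi-equivalences

$$\mathcal P\leftarrow\tau_{\le0}\mathcal P\to H^0\mathcal P$$

that respect stacking. In $H^0\mathcal P$ every object is isomorphic to the unit. By the Eckmann–Hilton argument, stacking morphisms is therefore multiplication in $E$. On twisted complexes this is $\otimes_E$. ∎

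Both lemmas also hold over any field.

## 4. The complex of the doubled knot

The next result is close in spirit to [LZ2, Theorem 1.1].

**Proposition 4.1.** *Over a field $\mathbf k$, we have $J\simeq\mathsf s_{\mathbf k}\sigma^{m_{\mathbf k}}\oplus Z$ in $\bar{\mathcal C}$.*

*Proof.* Drop the subscripts, and stack $P$ on top of (1). The map $G$ becomes the handle $G+2a$ at the SW end of $P$. This map and $c$ are null-homotopic by Lemma 3.1, so all three cones split. Also $P\sigma^m\simeq P$ and $PZ\simeq Z$. The Krull–Schmidt property of finite graded free complexes over $E\otimes\mathbf k$ gives

$$PJ\simeq\mathsf sP\oplus Z.$$

The cone of $J\to PJ$ is a complex of copies of $e$. The complex $Z$ is bounded, and $\operatorname{Hom}(Z,e)$ is acyclic because $eZ\simeq0$. Hence the inclusion $Z\to PJ$ lifts to $J$. The lift is split by $J\to PJ\to Z$, so $J\simeq J'\oplus Z$ for a finite twisted complex $J'$ on $\mathbb 1$ and $e$.

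For such a twisted complex $X$, let $\gamma(X)$ count the shifted copies of $\mathbb 1$ and $e$ that remain after Gaussian elimination. Equivalently, set $\epsilon,a,c,S$ to zero and take homology. This is an additive homotopy invariant. Taking the cone of $G$ or $c$ multiplies it by $1+h^{-1}q^{-2}$.

Stacking (1) on top of $\sigma^{-m}$ therefore gives

$$\gamma(J\sigma^{-m})=\gamma(\mathsf s\mathbb 1)+\gamma(Z\sigma^{-m}).$$

Thus $J'\sigma^{-m}$ reduces to the single generator $\mathsf s\mathbb 1$, and $J'\simeq\mathsf s\sigma^m$. ∎

**Definition.** A finite graded free complex $\Lambda$ over $\mathbb Z[u]$ is a *$p$-jump* if:

- $H(\Lambda\otimes\mathbf k)$ has rank one over $\mathbf k[u]$ for both $\mathbf k=\mathbb Q$ and $\mathbf k=\mathbb F_p$;
- the generators of the two torsion-free quotients have different weights.

**Proposition 4.2.** *Assume (H), and put $W=W(J)$ and $\Lambda=W/\zeta W$.*

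1. *$\Lambda$ is a $p$-jump.*
2. *There is an integer $A\ne0$ such that, for every $n$, there are $E$-linear chain maps $W^{\otimes n}\rightleftarrows\Lambda^{\otimes n}\otimes_{\mathbb Z[u]}E$ whose two composites are $A^2$.*

*Proof.* By Proposition 4.1, $W\otimes\mathbf k$ is equivalent to the sum of $\mathsf s_{\mathbf k}(E\otimes\mathbf k)$ and cones of powers of $u$. This gives the rank condition.

The tangle $Je$ is isotopic to $e$, so $Je\simeq\mathsf s_0e$ for a shift $\mathsf s_0$ independent of the field. Since $Ze\simeq0$, we get

$$\mathsf s_{\mathbf k}=\mathsf s_0(hq^2)^{m_{\mathbf k}}.$$

For part 1 it therefore suffices to show that $m_{\mathbb Q}\ne m_{\mathbb F_p}$.

For the Whitehead double in (H), write $BN(D)\simeq\operatorname{Hom}(Y,J)$, where $Y$ is a rational tangle joining NW to NE. By (F2), $c\simeq0$ on $Y$. Thus $\overline{\operatorname{Hom}}(Y,X)$ is the sum of two shifted copies of $\operatorname{Hom}(Y,X)$ for every complex $X$.

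Apply $\overline{\operatorname{Hom}}(Y,-)$ to Proposition 4.1. The contribution of $Z\simeq PZ$ is killed by $G$, by Lemma 3.1. So $s^{\mathbf k}(D)$ is determined by the free part of the homology of $\operatorname{Hom}(Y,\mathsf s_{\mathbf k}\sigma^{m_{\mathbf k}})$. This is a shifted complex of a two-bridge knot, and the Rasmussen invariant of an alternating knot does not depend on the field. Hence $m_{\mathbb Q}=m_{\mathbb F_p}$ would contradict (H).

For part 2, write the differential of $W$ as $d+\zeta\beta$, where $d$ is the differential of $\Lambda$. Over $\mathbb Q$ there is an equivalence $f_0+\zeta f_1$ from $W$ to a complex whose differential does not involve $\zeta$. The coefficient of $\zeta$ in the chain map equation shows that $f_0\beta$ is null-homotopic. Since $f_0$ is an equivalence, $\beta$ is null-homotopic over $\mathbb Q$.

Clearing denominators gives $A\zeta\beta=[d,\zeta\eta]$ over $\mathbb Z$. Summing over tensor factors gives $A\zeta\beta_n=[d,\zeta\eta_n]$, where $d+\zeta\beta_n$ is the differential of $W^{\otimes n}$. The required maps are $A+\zeta\eta_n$ and $A-\zeta\eta_n$. ∎

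By Lemma 3.2, reflecting $J$ in a horizontal plane replaces $W$ and $\Lambda$ by their duals. Both conclusions of Proposition 4.2 are preserved.

## 5. Large torsion detects localization

This section is purely algebraic. Superscripts $(i,j)$ denote degree and weight, and all tensor products are derived. We abbreviate $\Lambda^{\otimes n}$ to $\Lambda^n$. We write $\boxtimes$ for the external product, with $u_1$ acting on the first factor and $u_2$ on the second.

Call a perfect graded complex $N$ over $\mathbb Z[u_1,u_2]$ *diagonal* if $H(N\otimes\mathbb Q)[(u_1u_2)^{-1}]$ is killed by $u_1-u_2$ or by $u_1+u_2$. Consider the localization map

$$H(N\otimes\mathbb Q)\longrightarrow H(N\otimes\mathbb Q)[(u_1u_2)^{-1}].$$

In bidegree $(i,j)$, let $\rho^{i,j}(N)$ be the dimension of its target and $\kappa^{i,j}(N)$ its rank.

**Theorem 5.1.** *Let $\Lambda$ be a $p$-jump, shifted so that its rational free generator has bidegree $(0,0)$. After possibly replacing $\Lambda$ by its dual, there are an integer $\mu$ and numbers $L_n\to\infty$ with the following property. For every diagonal $N$, every $(i,j)$ and every constant $C_0$,*

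$$t_L\Big(H^{i+1,j}\big(N\otimes_{\mathbb Z[u_1,u_2]}(\Lambda^n\boxtimes\Lambda^n)\big)\Big)=\mu\,\rho^{i,j}(N)-\kappa^{i,j}(N)$$

*whenever $n$ is sufficiently large and $|L-L_n|\le C_0$.*

A graded complex is isomorphic to its twist by $u\mapsto-u$. We may therefore assume that the localization is killed by $\Delta=u_1-u_2$.

Extend scalars to $O=\mathbb Z_p[p^{1/d}]$, with $d$ sufficiently divisible. Let $F$ be its fraction field and $v$ its valuation, with $v(p)=1$. For $O$-modules, $t_L$ counts summands $O/p^\lambda$ with $\lambda>L$. The extension of scalars does not change $t_L$. Put $R=O[u]$. The letter $C$ denotes constants independent of $n$.

### Step 0. Working up to bounded powers of $p$

Consider sequences $(X_n)$ in a derived category of graded modules, with morphism groups $(\prod_n\operatorname{Hom}(X_n,Y_n))[1/p]$. They form a triangulated category on which tensor products are defined. Write $\approx$ for isomorphism in this category.

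Explicitly, $X_n\approx Y_n$ means that there are maps in both directions whose composites are $p^C$. In that case, in every bidegree with finitely generated homology,

$$t_{L+C}(HX_n)\le t_L(HY_n)\le t_{L-C}(HX_n).\tag{2}$$

Fixed perfect complexes that are equivalent over $F$ give isomorphic constant sequences, by clearing denominators. We may thus regard perfect complexes over $F[u]$ or $F[u_1,u_2]$, and maps between them, as constant sequences.

### Step 1. A piecewise linear function

For $r\ge0$ put $v_r(\alpha u^j)=v(\alpha)+jr$. For a closed interval $I\subset[0,\infty)$, possibly a point or unbounded, let $R_I\subset F[u^{\pm1}]$ be spanned by the monomials with $v_r\ge0$ for all $r\in I$.

The nonzero minors of the differentials of $\Lambda$ are monomials. Choose rational numbers $0=r_0<\dots<r_\ell$ so that their valuations have a constant order on each of the intervals

$$I_k=[r_k,r_{k+1}]\quad(k<\ell),\qquad I_\ell=[r_\ell,\infty).$$

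Over $R_I$, for $I=I_k$, an entry of least valuation in a differential divides every entry. It can be used to split off a two-term complex. The entries of the successive Schur complements are ratios of minors with a common denominator, so the procedure can be repeated. Since $\Lambda$ has rank one, we obtain

$$\Lambda\otimes R_I\cong\mathcal L_I\oplus\bigoplus\operatorname{Cone}(\text{nonzero monomial}),\tag{3}$$

with $\mathcal L_I$ free of rank one. After subdividing $I_\ell$ once more, we may assume that the monomials occurring on the last interval are totally ordered by divisibility.

Identify $H(\Lambda\otimes F[u^{\pm1}])$ with $F[u^{\pm1}]$. Then $\mathcal L_I$ is generated by a monomial $\alpha_Iu^{j_I}$. Define

$$\nu(r)=v(\alpha_I)+j_Ir\qquad(r\in I).$$

The definitions agree at a common endpoint $r$, since both describe the lattice $\mathcal L_r=H(\Lambda\otimes R_{\{r\}})/\text{torsion}$. Thus $\nu$ is continuous and piecewise linear. It is analogous to the Upsilon function of [OSS].

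Put $R'=R_{I_\ell}=O[z]$, where $z=u/p^{r_\ell}$. Base change along $R'\to F[u]$ shows that $j_{I_\ell}=0$. Rescale the identification so that $\nu=0$ on $I_\ell$.

There is also a map $R_{I_0}\to\mathbb F_p[u]$ that kills the monomials with $v_0>0$. Base change along it shows that $j_{I_0}$ is the weight of the free generator modulo $p$. This weight is nonzero, so **$\nu$ is not constant**.

Dualizing $\Lambda$ replaces $\nu$ by $-\nu$. We may therefore arrange that

$$\nu\text{ attains its minimum to the right of all its maximum points.}\tag{4}$$

Put $V=\max\nu$ and $B=\max\nu-\min\nu$. By (4), $V>0$. Let $\eta_0>0$ be the smallest gap between distinct values $\nu(r_k)$, and set

$$L_n=2nB-n\eta_0/2.$$

Note that $\eta_0\le V\le B$.

### Step 2. The tensor powers

Checking separately in nonnegative and negative weights shows that the Čech sequence

$$0\to R\to\bigoplus_{k=0}^{\ell}R_{I_k}\to\bigoplus_{k=1}^{\ell}R_{\{r_k\}}\to0$$

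is exact. Tensor it with $\Lambda^n$ and apply (3). The free summand $\mathcal L_I^n$ is spanned by the monomials with $v_r\ge n\nu(r)$ on $I$.

On a bounded interval, every monomial in (3) divides a fixed power of $p$. All summands of the $n$-th tensor power other than $\mathcal L_I^n$ are therefore $\approx0$.

On the last interval, the tensor product of the cones of two comparable monomials is two shifted copies of the cone of the smaller one. Also $R'/(\alpha z^k)\approx R/u^k$. Hence

$$\Lambda^n\otimes R'\approx R'\oplus Z_n,$$

where $Z_n$ is a sum of shifted modules $R/u^k$, with $k$ bounded independently of $n$.

The map from $Z_n$ to $\mathcal L^n_{r_\ell}$ vanishes in our category, since $u$ is nilpotent on the source and invertible on the target. It follows that

$$\Lambda^n\approx\Gamma_n\oplus Z_n,\qquad \Gamma_n=\Big[\bigoplus_{k=0}^{\ell}\mathcal L^n_{I_k}\to\bigoplus_{k=1}^{\ell}\mathcal L^n_{r_k}\Big].\tag{5}$$

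Under these identifications, $\Lambda^n\to\Lambda^n\otimes R'$ is the sum of the projection $\Gamma_n\to R'$ and the identity of $Z_n$.

The differential of $\Gamma_n$ is injective on the sum of the terms with $k<\ell$. Let $M_n$ be the cokernel of this restriction. There is then a triangle

$$\Gamma_n\to R'\xrightarrow{\iota}M_n.\tag{6}$$

The element $z^{-1}=p^{r_\ell}/u$ acts on $M_n$, so $u$ is invertible on $M_n$ in our category. Let $M_{n,0}$ be the weight-zero part of $M_n$, and put $g_n=\iota(1)$.

We have the bounds

$$p^{nB}\operatorname{Tors}H(\Gamma_n)=0,\qquad p^{nB}M_{n,0}=0,\qquad p^{nV}g_n=0.\tag{7}$$

Indeed, $H^0(\Gamma_n)$ is torsion-free. Take a monomial of weight $j$ in $\mathcal L^n_{r_k}$ and multiply it by $p^{nB}$. If $j\ge0$, the result lies in all the lattices to the right of $r_k$. If $j\le0$, it lies in all those to the left. In either case it is a boundary, and for $j=0$ it is already zero in $M_n$. Finally, $p^{nV}$ lies in every lattice.

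### Step 3. The largest summands

**Lemma 5.2.** *There is an integer $\mu$ such that, for fixed $C$, large $n$, $|L-L_n|\le C$ and $0\le\tau\le nV+C$,*

$$t_L(M_{2n,0})=\mu,\qquad t_L(M_{2n,0}/p^\tau g_{2n})=\mu-1.$$

*Proof.* Put $f_k=2n\nu(r_k)$. The module $M_{2n,0}$ has generators $p^{f_k}[k]$ for $1\le k\le\ell$ and relations

$$p^{\max(f_k,f_{k+1})}([k]-[k+1])=0\quad(0\le k<\ell),\qquad [0]=0.$$

Think of vertex $k\ge1$ as appearing at time $f_k$, and of each edge as appearing at the time given by its exponent. Vertex $0$ is always present. Dividing by $p^\tau g_{2n}$ adds an edge from $\ell$ to $0$ at time $\tau$.

Process the edges in order of time, as in the elder rule of persistent homology. An edge within a component is redundant. Suppose an edge at time $t$ joins two components. Its relation can be rewritten as $p^t([k]-[k'])=0$, where $k,k'$ are their oldest vertices and $k$ is the younger of the two. This splits off a summand $O/p^{t-f_k}$.

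In both modules, every resulting exponent is either $2nB$ or at most $2nB-n\eta_0+C$. So $t_L$ counts the summands of exponent $2nB$. These correspond to the components, just before time $2nV$, that contain a minimum of $\nu$ and do not contain vertex $0$.

Let $\mu$ be the number of such components without the extra edge. By (4), the component of $\ell$ is one of them. Since $\tau<2nV$, the extra edge joins this component to $0$ and lowers the count by one. ∎

### Step 4. Terms involving $Z_n$

Expand $N\otimes(\Lambda^n\boxtimes\Lambda^n)$ using (5). The cone of $u_1^k$ on $N$ is perfect over $O[u_2]$. Over $F$ it is therefore a finite sum of shifts of $F[u_2]$ and $F[u_2]/u_2^l$.

By (5) and (7), the torsion of $H(\Lambda^n)$ is killed by $p^{nB+C}$. Since $u$ is invertible on $M_n$,

$$\Lambda^n\otimes R/u^l\approx(R'\oplus Z_n)\otimes R/u^l,$$

and this has bounded torsion. Thus all terms involving $Z_n$ have torsion killed by $p^{nB+C}$. They do not contribute to $t_L$ for large $n$. It remains to treat $N\otimes(\Gamma_n\boxtimes\Gamma_n)$.

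### Step 5. Separating the diagonal from the axes

Over $F$, the support of $N$ lies in $\{u_1u_2\Delta=0\}$. Consider the three localizations of $N\otimes F$ at $u_1u_2$, $u_2\Delta$ and $u_1\Delta$. The localized rings are graded principal ideal domains, so each localized complex is equivalent to its homology.

Since $N$ is perfect, the map to their sum factors through finitely generated submodules of these homologies:

$$N\otimes F\to N_\Delta\oplus N_1\oplus N_2.\tag{8}$$

Choose the submodules large enough to generate the localizations. Then:

- the cone of (8) has homology of finite length;
- $N_\Delta$ is a sum of shifts of $F[u_1,u_2]/\Delta$;
- $N_1$ is killed by a power of $u_1$ and is finite free over $F[u_2]$, and symmetrically for $N_2$.

Let $Q_n$ be the cone of $\Gamma_n\boxtimes\Gamma_n\to R'\boxtimes R'$. By (6) it is built from $M_n\boxtimes R'$, $R'\boxtimes M_n$ and $M_n\boxtimes M_n$. On each of these, some $u_i$ is invertible. Tensoring with $Q_n$ therefore kills the cone of (8), and

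$$N\otimes Q_n\approx(N_\Delta\oplus N_1\oplus N_2)\otimes Q_n.$$

We identify the terms on the right, together with the maps into them from the corresponding terms with $R'\boxtimes R'$.

*The axes.* The element $u_1$ is nilpotent on $N_1$, whereas $u$ is invertible on $M_n$ and on $R'/R$. Hence the map $N_1\otimes(R'\boxtimes R')\to N_1\otimes Q_n$ is isomorphic to

$$1\otimes\iota:\ N_1\otimes_{O[u_2]}R'\to N_1\otimes_{O[u_2]}M_n.$$

This is a finite sum of shifts of $\iota:R'\to M_n$. The same holds for $N_2$.

*The diagonal.* Restricting $Q_n$ to $\Delta=0$ gives the cone of $\Gamma_n\otimes_R\Gamma_n\to R'\otimes_RR'$. Note that

$$R'\otimes_RR'=O[z,z']/p^{r_\ell}(z-z')\approx R'.$$

Take the tensor square over $R$ of the map $\Lambda^n\to\Lambda^n\otimes R'$. By (5), it is the sum of $\Gamma_n\otimes\Gamma_n\to R'\otimes R'$ and maps involving $Z_n$. The latter are isomorphisms, since $Z_n\otimes_RM_n\approx0$. But this tensor square is also the map $\Lambda^{2n}\to\Lambda^{2n}\otimes R'$, whose cone is $M_{2n}$. Thus each summand of $N_\Delta$ contributes a shift of

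$$\iota:R'\to M_{2n}.$$

### Step 6. The count

Fix $(i,j)$, and abbreviate $\rho=\rho^{i,j}(N)$ and $\kappa=\kappa^{i,j}(N)$. Consider the exact sequence

$$H^{i,j}(N\otimes(R'\boxtimes R'))\xrightarrow{\phi_n}H^{i,j}(N\otimes Q_n)\to H^{i+1,j}(N\otimes(\Gamma_n\boxtimes\Gamma_n))\to H^{i+1,j}(N\otimes(R'\boxtimes R')).$$

The outer groups are finitely generated and independent of $n$, and the second group is torsion. So the torsion of the third group is $\approx\operatorname{coker}\phi_n$.

Powers of $z^{-1}$ identify each fixed weight of $M_n$ with $M_{n,0}$, up to $\approx$. Put $M=M_{2n,0}$ and $g=g_{2n}$. By Step 5 and (7), we may regard $\phi_n$ as a map from a fixed finitely generated module to $A_n\oplus M^\rho$ with these properties:

- $p^{nB+C}A_n=0$;
- the component of $\phi_n$ in $A_n$ is killed by $p^{nV+C}$;
- the other component is a fixed map of rank $\kappa$ to $O^\rho$, followed by $1\mapsto g$ in each coordinate.

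The rank is $\kappa$ because the first component of (8) induces the localization map. Putting the fixed map into Smith form gives surjections

$$A_n\oplus M^{\rho-\kappa}\oplus(M/p^{nV+C}g)^\kappa\ \twoheadrightarrow\ \operatorname{coker}\phi_n\ \twoheadrightarrow\ M^{\rho-\kappa}\oplus(M/g)^\kappa.$$

The function $t_L$ cannot increase under a surjection of finite modules. By Lemma 5.2, both ends have

$$t_L=\mu(\rho-\kappa)+(\mu-1)\kappa=\mu\rho-\kappa$$

for large $n$ and all $L$ within any fixed distance of $L_n$. Together with (2) and Step 4, this proves Theorem 5.1. ∎

## 6. Mutation changes the localization rank

We return to $(h,q)$ bidegrees. Put

$$T=[e_3\xrightarrow{b}e_2\xrightarrow{a}e_1\xrightarrow{S}\mathbb 1]\simeq\sigma^3.$$

Up to a common shift, the complexes of $\Pr(X,Y,\sigma^3,\sigma^{-3})$ and $\Pr(X,\sigma^3,Y,\sigma^{-3})$ are

$$\Pi(X,Y)=\operatorname{Hom}(T,X+Y+T),\qquad \Pi'(X,Y)=\operatorname{Hom}(T,X+T+Y).$$

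Let $c_1,c_2$ denote $c$ acting on $X,Y$. Adjoining exterior variables with $d\epsilon_i=c_i$ gives dg bifunctors $\bar\Pi,\bar\Pi'$ on $\bar{\mathcal C}$. Define dg modules over $E\otimes E$ by

$$N=\bar\Pi(P,P),\qquad N'=\bar\Pi'(P,P).$$

They are perfect over $\mathbb Z[u_1,u_2]$. Indeed, the Koszul complex of $u_1,u_2$ on $N$ is equivalent to $\bar\Pi(U_1,U_1)$. This is a finite complex over $\mathbb Z[G]$ on which $G\simeq0$, so its homology is finitely generated over $\mathbb Z$. The $q$-degrees of $N$ are bounded above, so graded Nakayama shows that $H(N)$ is finitely generated over the regular ring $\mathbb Z[u_1,u_2]$. The same argument applies to $N'$.

**Proposition 6.1.** *Both $N$ and $N'$ are diagonal. In bidegree $(h,q)=(-1,-2)$,*

$$\rho(N)=\rho(N')=2,\qquad \kappa(N)\le1,\qquad \kappa(N')=2.$$

*Proof.* Work over $\mathbb Q$.

**The localizations.** Inverting $u$ turns $P$ into the periodic complex with terms $e_k$, $k\in\mathbb Z$. The localization map is the identity on $e_k$ for $k\ge1$ and is $S:\mathbb 1\to e_0$.

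Label $e_{2k-1}$ by $u^k$ and $e_{2k}$ by $u^k\theta$, where $\theta$ is an exterior variable. The localizations of $\Pi(P,P)$ and $\Pi'(P,P)$ both have the form

$$\operatorname{End}(T)\otimes\textstyle\bigwedge(\theta_1,\theta_2)\otimes\mathbb Q[u_1^{\pm1},u_2^{\pm1}],$$

with differential

$$D=d+a\,\partial+u_1^{-1}b_1\theta_1+u_2^{-1}b_2\theta_2,\qquad \partial=\partial_{\theta_1}+\partial_{\theta_2}.$$

Here $b_1=b_L:=x_{NW}+x_{SW}$. For $\Pi$ we have $b_2=b_L$, whereas for $\Pi'$ we have $b_2=b_R:=x_{NE}+x_{SE}$.

Since $T$ is invertible, $\operatorname{End}(T)$ has homology only for $h=0$, equal to $\operatorname{End}(\mathbb 1)$. Each strand of $T$ passes three crossings, so (F2) gives $x_{SW}\simeq-x_{NE}$ and $x_{SE}\simeq-x_{NW}$. Thus

$$H\operatorname{End}(T)=\mathbb Q[a,b_L]/(ab_L),\qquad b_R=-b_L\ \text{ on homology}.$$

The truncation maps with respect to $h$,

$$\operatorname{End}(T)\leftarrow\tau_{\le0}\operatorname{End}(T)\to H\operatorname{End}(T),\tag{9}$$

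are quasi-isomorphisms of bounded complexes and commute with dots. We may therefore replace $\operatorname{End}(T)$ by its homology. The differential becomes

$$D=a\,\partial+b_L\,\omega,\qquad \omega=u_1^{-1}\theta_1+\varsigma u_2^{-1}\theta_2,$$

where $\varsigma=1$ for $\Pi$ and $\varsigma=-1$ for $\Pi'$.

Both $\partial$ and multiplication by $\omega$ are exact on the exterior algebra, and their kernels intersect trivially. So homology occurs only in polynomial degree one in $a,b_L$. There the cycles are generated by

$$a,\qquad b_L\theta_1\theta_2,\qquad a(\theta_2-\theta_1),\qquad b_L\omega.$$

The last two are $D(\theta_1\theta_2)$ and $D(1)$. The remaining relations are

$$D\theta_1=a-\varsigma u_2^{-1}b_L\theta_1\theta_2,\qquad D\theta_2=a+u_1^{-1}b_L\theta_1\theta_2.$$

The localized homology is consequently

$$\mathbb Q[u_1^{\pm1},u_2^{\pm1}]/(u_1+\varsigma u_2)\cdot[a].\tag{10}$$

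The class $[a]$ lies on the terms $e_{-1},e_{-1}$ and has bidegree $(2,4)$. So $u_1[a]$ has bidegree $(0,0)$.

The operators $c_i$ vanish after localization. The localized homologies of $N$ and $N'$ are therefore (10) tensored with $\bigwedge(\epsilon_1,\epsilon_2)$. Both complexes are diagonal, and in bidegree $(-1,-2)$ their localized homologies have the basis

$$\epsilon_1u_1[a],\qquad \epsilon_2u_1[a].$$

**The rank for $N$.** Let $T^*$ be the horizontal dual of $T$. The composite $e\to T+T^*\to e$ of coevaluation and evaluation has one contribution from each term of $T$. The contribution of $\mathbb 1$ contains an undotted sphere and vanishes. Each of the three copies of $e$ contributes $\pm1$. The composite is thus an odd multiple of the identity.

It follows that $\operatorname{Hom}(e,P+P)$ is a summand of $\Pi(P,P)$, compatibly with $u_i$ and $c_i$. The calculation above applies equally with $e$ in place of $T$, so this summand carries all of the localized homology.

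The closure of $\mathbb 1+\mathbb 1$ consists of two circles, with dots $x,x'$. The summand is one-dimensional in bidegree $(0,0)$, spanned by the state $\mathbf g$ that labels both circles by $1$. In bidegree $(-1,-2)$ it has two generators, coming from $e_1+\mathbb 1$ and $\mathbb 1+e_1$. Each has boundary $\pm(x+x')\mathbf g$. On the other hand,

$$c_1\mathbf g=(x'-x)\mathbf g=-c_2\mathbf g.$$

Thus a cycle $(\lambda_1\epsilon_1+\lambda_2\epsilon_2)\mathbf g+\xi$ of bidegree $(-1,-2)$, with $\xi$ not involving the $\epsilon_i$, must have $\lambda_1=\lambda_2$. The term $\xi$ contributes nothing to localized homology, because (10) lies in even $h$. Hence $\kappa(N)\le1$.

**The rank for $N'$.** Define $\mathbf z\in\operatorname{Hom}(T,P+T+P)$ to have exactly two nonzero components,

$$e_3\xrightarrow{\ S\ }e_1+e_2+\mathbb 1,\qquad e_3\xrightarrow{\ \pm S\ }\mathbb 1+e_2+e_1.$$

It has bidegree $(0,0)$. We check that it is a cycle for one choice of sign.

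No differential of $T$ enters $e_3$. The differential $a$ of the middle column vanishes on both targets, because the column $\mathbb 1$ joins the top arc to the bottom arc. The remaining two terms of $d\mathbf z$ are, up to sign, the same double saddle into $\mathbb 1+e_2+\mathbb 1$. Choose the sign so that they cancel.

Moreover, $c_1\mathbf z=c_2\mathbf z=0$, since $c$ vanishes on $e$ and $cS=0$. So $\epsilon_1\mathbf z$ and $\epsilon_2\mathbf z$ are cycles of $N'$.

Let $f\in\operatorname{End}(T)$ be the single component $b:e_3\to e_2$. The localization of $\mathbf z$ is $\pm f\cdot(u_1\theta_2\pm u_2\theta_1)$. It is a cycle, and $b_Lf=b_Rf=bf\ne0$. This forces the inner sign to be $+$. Put $y=u_1\theta_2+u_2\theta_1$.

Let $\pi\in\operatorname{End}(T)$ be the projection onto $e_3$, so that $d\pi=f$. We have $b_L\pi=b_R\pi$ and $(u_1^{-1}\theta_1+u_2^{-1}\theta_2)y=0$. Therefore

$$D(\pi y)=fy+(u_1+u_2)\,a\pi.$$

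The chain map $a\pi$ is homotopic to $a\cdot\mathrm{id}_T$, by the homotopy given by the identity $e_1\to e_2$. It therefore maps to $a$ under (9). So the class of $\mathbf z$ in (10) is

$$\pm(u_1+u_2)[a].$$

For $\Pi'$ the relation in (10) is $u_1=u_2$, so this class is $\pm2u_1[a]$. The cycles $\epsilon_1\mathbf z$ and $\epsilon_2\mathbf z$ thus localize to a basis, and $\kappa(N')=2$. ∎

## 7. Proofs of the main theorems

### Proof of Theorem 1.2

By Proposition 4.2, $\Lambda=W(J)/\zeta$ is a $p$-jump. Reflect $J$ if necessary and shift its complex so that Theorem 5.1 applies.

By Lemma 3.2,

$$\bar\Pi(PJ^n,PJ^n)\simeq N\otimes_{E\otimes E}(W^{\otimes n}\boxtimes W^{\otimes n}).$$

By part 2 of Proposition 4.2, after tensoring with $\mathbb Z_p$ this is $\approx N\otimes_{\mathbb Z[u_1,u_2]}(\Lambda^n\boxtimes\Lambda^n)$. The same holds for $\bar\Pi'$ and $N'$.

Apply Theorem 5.1, inequality (2) and Proposition 6.1. For large $n$, in bidegree $(h,q)=(0,-2)$,

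$$t_{L_n}\big(H\bar\Pi(PJ^n,PJ^n)\big)\ge2\mu-1,\qquad t_{L_n}\big(H\bar\Pi'(PJ^n,PJ^n)\big)=2\mu-2.\tag{11}$$

Fix such an $n$. The standard complex of $\sigma^k$ agrees with $P$ for $h\ge-k$, and all other factors are bounded. For large $m$, therefore, (11) remains true when the two projectors are replaced by $\sigma^{2m}$ and $\sigma^{2m+1}$.

The resulting complexes are the Koszul complexes of $c_1,c_2$ on $BN(K_{n,m})$ and $BN(K'_{n,m})$. The grading shifts are the same for both, since mutation preserves the numbers of positive and negative crossings.

In a pretzel knot with one even and three odd columns, the two strands of the even column are oriented in parallel. A plane curve passes through crossings an even number of times between its two visits to any given crossing. So the two top ends of the even column are separated by an odd number of passages. By (F2), $c_1\simeq\pm G$, while $c_2$ is homotopic to $0$ or $\pm G$.

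The homotopies commute with dots. Each Koszul complex is therefore equivalent to

$$\operatorname{Cone}(G)\oplus h^{-1}q^{-2}\operatorname{Cone}(G).$$

By (F1), its homology is two shifted copies of reduced Khovanov homology. If $t_{L_n}$ agreed on $\widetilde{Kh}(K_{n,m})$ and $\widetilde{Kh}(K'_{n,m})$ in every bidegree, the two numbers in (11) would be equal. They are not. ∎

### Proof of Theorem 1.1

Hypothesis (H) holds for $p=2$ and $p=3$. Choose $K,K'$ from Theorem 1.2 with $L=L_n\ge r$. If $t_L$ also distinguishes their unreduced homologies, we are done.

Otherwise, take the connected sum of each knot with a trefoil $3_1$. The results are again related by one mutation. The complex $BN(3_1)$ is a sum of shifts of $\mathbb Z[G]$ and $\operatorname{Cone}(G)$. The cone of $2x$ on $\mathbb Z[x]/(x^2)$ has homology $\mathbb Z^2\oplus\mathbb Z/2$. So (F1) gives, with shifts independent of $K$,

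$$Kh(K\#3_1)\cong Kh(K)\oplus\widetilde{Kh}(K)^{\oplus2}\oplus\widetilde{Kh}(K;\mathbb F_2),\qquad \widetilde{Kh}(K\#3_1)\cong\widetilde{Kh}(K)^{\oplus3}.$$

Record the values of $t_L$ in all bidegrees as a Laurent polynomial in $h,q$. The $\mathbb F_2$ term contributes nothing because $L\ge1$. The terms $Kh(K)$ and $Kh(K')$ contribute equally by assumption.

In each theory, the difference between the polynomials of $K\#3_1$ and $K'\#3_1$ is therefore a nonzero polynomial times the nonzero difference for $\widetilde{Kh}(K)$ and $\widetilde{Kh}(K')$. Hence $t_L$ distinguishes both their reduced and their unreduced homologies. ∎
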